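\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{assum}[teo]{Assumption}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{rk}[teo]{Remark}

\def\F{{\mathbb F}}
\def\Fb{\overline{\mathbb F}_q}
\def\PP{{\mathbb P}}
\def\cT{{\mathcal T}}
\def\E{{\mathbf E}}
\def\A{{\mathbf A}}
\def\Prob{{\mathbf P}}
\def\1{{\mathbf 1}}
\def\b{\beta}
\def\e{\varepsilon}
\def\s{\sigma}
\def\Gal{\operatorname{Gal}}
\def\Per{\operatorname{Per}}
\def\emb{\operatorname{emb}}

\begin{document}

\title[Images of iterates over finite fields]
{Images of iterates and periodic points of rational maps over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every polynomial $x^2+a$, $a\ne 0,-2$, over a field $\F_q$ of odd order,
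we show that the image of the $n$-th iterate has $(2+o(1))q/n$ elements when
$n\to\infty$ and $n=o(\log q)$, and that there are $O(q/\log q)$ periodic
points. Earlier bounds saved a factor $\log\log q$. Analogous results hold
for rational maps of any degree whose critical orbits are not too short.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $f$ be a rational function of degree $d\ge 2$ over a finite field $\F_q$,
and let $f^n$ be its $n$-th iterate. The sets $f^n(\PP^1(\F_q))$ decrease, and
their intersection is the set $\Per(f)$ of \emph{periodic points}. We write
$$
I_n(f)=\#f^n(\PP^1(\F_q)).
$$
For a random self-map of a set with $q$ elements the $n$-th image has about
$2q/n$ elements, and the number of periodic points has order $\sqrt q$
\cite{FO}. Pollard's factoring method \cite{Pollard} rests on the belief that
a polynomial such as $x^2+1$ behaves in the same way. It is a long-standing
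problem to prove this for as large a range of $n$ as possible (see
\cite{HB,Juul} and \cite[Questions 1.1 and 1.2]{BJKL}). Some maps must be
excluded: $x^2$ and $x^2-2$ can have a positive proportion of periodic points
\cite{MT}.

The known results go back to Odoni's work on Galois groups of iterates
\cite{Odoni}. The proportion of periodic points was shown to have lower limit
zero for reductions of maps with independent critical orbits \cite{JKMT}, for
most quadratic maps \cite{BJKL}, for tame polynomials other than the Chebyshev
ones \cite{FR}, and for further rational maps \cite{Radi}. Averages over
families were treated in \cite{Garton}. For fixed $n$, the size of the image
was computed for $x^2+1$ in \cite{Shao}, and with explicit error terms by
Heath-Brown \cite{HB} for quadratic polynomials and by Juul \cite{Juul} in
higher degree, assuming that the critical orbits do not collide. These
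formulas are valid for $n$ up to a multiple of $\log\log q$. They give the
bound $O(q/\log\log q)$ for the number of periodic points and for the length
of an orbit, which is the best one known to us, even for $x^2+1$.

There are two reasons for the double logarithm. The splitting field of
$f^n(x)-t$ has doubly exponential degree in $n$. Also, when a fixed integer
polynomial is reduced modulo $p$, its critical orbits are guaranteed not to
collide only for about $\log\log p$ steps.

We remove both obstacles and determine the size of the image in the
logarithmic range. Let $q$ be odd and $f=x^2+a$, where $a\in\F_q$ is any
element other than $0$ and $-2$. We prove (Theorem \ref{teo:quadratic}), with
absolute constants, that $I_n(f)\asymp q/n$ for $n$ up to a constant multiple
of $\log q$, that
$$
I_n(f)=(2+o(1))\,\frac qn\qquad\mbox{if } n\to\infty,\ n=o(\log q),
$$
and that
$$
\#\Per(f)\ll \frac q{\log q}.
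$$
The last bound holds for the length of every orbit as well. Theorem
\ref{teo:general} extends these statements to rational maps of any degree,
with $2$ replaced by $2/\s^2$ for a certain integer $\s^2$, provided that this
integer is not zero. It applies, for example, if every critical orbit has at
least $70d^3$ points. Corollary \ref{cor:numberfield} treats reductions of a
map over a number field. The expected bound $q^{1/2+o(1)}$ for $\#\Per(f)$
remains open.

Our starting point is the method of Fel'shtyn, Leonov and Troitsky \cite{FLT}.
They view the Reidemeister classes of an automorphism of a group $G$ acting on
a rooted tree as conjugacy classes in a coset of $G$. They tell these classes
apart by counting fixed vertices, and they alter the count by elements which
act only deep in the tree or on one subtree. We apply this to the Frobenius
coset of the iterated monodromy group. Elements supported on one subtree make
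distant parts of the fixed tree independent, whatever the critical orbits do
later. We then bound the image using only configurations of five points.
These lie on curves whose genus is singly exponential in $n$.

Several other ideas are borrowed. Counting moments of fibres by points on
curves is the approach of \cite{HB}. Lemma \ref{lem:comm}, its use with
inertia groups, and Assumption \ref{ass:noB} are versions of the commutator
trick and the exceptional sets of Fari\~na-Asategui and Radi \cite{FR}. The
decomposition of a tree along a marked path is standard for branching
processes \cite{LPP}, and a division into thick and thin trees is used for
critical percolation in \cite{KN}.

\section{Preliminaries on iterated monodromy groups}
Throughout, $f\in\F_q(x)$ is separable of degree $d\ge 2$. Let $\Omega$ be a
separable closure of $\F_q(t)$. The sets $f^{-n}(t)\subset\Omega$ are the
levels of a $d$-regular rooted tree $T$, in which $f(v)$ is the parent of $v$.
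The subtree with root $v$ is denoted by $T_v$.

Let $G$ be the group induced on $T$ by $\Gal(\Omega/\Fb(t))$. It is compact
and transitive on each level. The elements of $\Gal(\Omega/\F_q(t))$ which act
on $\Fb$ as the $q$-th power map induce a coset $G\varphi$, and $\varphi$
normalizes $G$.

For every vertex $v$ there is an $\Fb$-automorphism of $\Omega$ taking $t$ to
$v$. It identifies $T$ with $T_v$. It also identifies $G$ and $G\varphi$ with
the sets induced on $T_v$ by those of their elements which fix $v$. This
identification is unique up to an element of $G$.

Let $N$ be a closed normal subgroup of $G$ and $v$ a vertex of level $n$. The
stabilizer of $v$ in $N$ induces on $T_v$ a closed normal subgroup of $G$,
which depends only on $n$. We denote it by $N_n$. Then
$$
G_n=G,\qquad (N_m)_n=N_{m+n},\qquad [N,M]_n\supset[N_n,M_n],
$$
where commutator subgroups are taken closed.

The \emph{rigid stabilizer} of a vertex $v$ consists of the elements of $G$
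which fix all vertices outside $T_v$. For $v$ of level $1$ it induces on $T_v$
a closed normal subgroup of $G$, independent of $v$. We denote this subgroup
by $K$.

\begin{lem}\label{lem:comm}
Let $g\in G$ fix two vertices $u,w$ of level $n$ and act trivially on $T_u$.
If a closed normal subgroup $N$ is transitive on level $n$, then the
restriction of $g$ to $T_w$ lies in $N_n$. Moreover, $K\subset[G,G]_1$.
\end{lem}

\begin{proof}
Choose $h\in N$ with $hw=u$. Then $h^{-1}g^{-1}h$ is trivial on $T_w$, so the
commutator $gh^{-1}g^{-1}h\in N$ agrees with $g$ on $T_w$. For the last
statement, apply the same computation with $n=1$, $u\ne w$, $h\in G$, and $g$
in the rigid stabilizer of $w$.
\end{proof}

\section{Reidemeister classes and rational preimages}
Multiplication by $\varphi$ takes the Reidemeister classes of the automorphism
$g\mapsto\varphi g\varphi^{-1}$ of $G$ to the $G$-conjugacy classes in
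$G\varphi$, as in \cite{FLT}. For $g\in G\varphi$ let $\cT_g$ be the subtree of
vertices fixed by $g$. Its isomorphism type depends only on the class of $g$.
We choose $g$ according to the Haar probability measure of the coset and write
$\E$ for the expectation.

For $z\in\PP^1(\F_q)$ let $\cT_z$ be the rooted tree whose $n$-th level
consists of the points $y\in\PP^1(\F_q)$ with $f^n(y)=z$. We write $\A$ for
the average over all $z$. For either kind of tree, $X_n$ denotes the number of
vertices of level $n$. Thus
\begin{equation}\label{eq:mean}
\A X_n=1,\qquad I_n(f)=(q+1)\,\A\1_{X_n>0}.
\end{equation}

For a finite rooted tree $S$, let $\emb(S,\cT)$ be the number of
root-preserving embeddings of $S$ into $\cT$, and put
$$
e(S)=\E\,\emb(S,\cT_g).
$$
By the orbit-counting lemma for a coset, $e(S)$ is the number of $G$-orbits of
embeddings $S\to T$ which are preserved by $\varphi$. In particular, $e(S)=1$
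if $S$ is a path starting at the root.

\begin{lem}\label{lem:weil}
If $S$ has at most $k$ leaves and height at most $n$, where $n\ge1$, then
$$
\A\,\emb(S,\cT_z)=e(S)+O_{d,k}(d^{3kn}q^{-1/2}).
$$
\end{lem}

\begin{proof}
The map $f^n$ has at most $2dn$ critical values, and $\emb(S,\cT_z)\le d^{kn}$
for every $z$. So these values can be discarded. Over their complement the
Galois set of embeddings $S\to T$ defines a finite \'etale cover $Z$ of degree
at most $d^{kn}$. Its rational points over $z$ are the embeddings $S\to\cT_z$.
The geometric components of $Z$ correspond to the $G$-orbits. Exactly $e(S)$
of them are defined over $\F_q$, and the others have no rational points.

The function field of a component is $\Fb(y_1,\dots,y_k)$, where the $y_i$ are
the images of the leaves. The field $\Fb(y_1,\dots,y_i)$ has degree at most
$d^n$ over $\Fb(y_1,\dots,y_{i-1})$ and at most $d^{(i-1)n}$ over $\Fb(y_i)$.
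By Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti}, its genus satisfies
$g_i\le d^ng_{i-1}+d^{in}$. Since $g_1=0$, we get $g_k\le kd^{kn}$. There are
at most $d^{kn}$ components, each with at most $2dn\,d^{kn}$ punctures. The
Hasse--Weil bound finishes the proof.
\end{proof}

The \emph{shape} of a tuple of vertices $(y_1,\dots,y_k)$ is the isomorphism
type of the tree spanned by the root and these vertices, with the $y_i$
marked. The number of tuples of a given shape $S$ in $\cT$ is $\emb(S,\cT)$.

\section{Groups with bounded delay}
\begin{dfn}
We say that $f$ has \emph{delay} $b$ if $K_b=G$. In this case $K_n=G$ for all
$n\ge b$.
\end{dfn}

In this section and the next, $f$ has delay $b$. Implied constants depend only
on $d$, $b$ and any displayed subscripts. Put $\b_k=(k+1)(b+1)$. A
\emph{fork} of a rooted tree is a vertex with more than one child.

\begin{lem}\label{lem:indep}
Let $v$ be a vertex of $T$, and let $y_1,\dots,y_k$ be vertices outside $T_v$.
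Suppose that all forks of the tree spanned by the root, $v$ and the $y_i$
which are ancestors of $v$ have distance at least $\b_k$ from $v$. Then the
stabilizer of $v,y_1,\dots,y_k$ in $G$ induces the whole of $G$ on $T_v$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_r$, $r\le k$, be these forks, starting from the one nearest
to the root. Let $c_i$ be the child of $w_i$ on the path to $v$, and let $c_0$
be the root. We construct closed normal subgroups $N^{(i)}$ of $G$ such that
\begin{enumerate}
\item each element of $N^{(i)}$, viewed on $T_{c_i}$, is induced by an element
of $G$ which fixes $c_i$ and all the $y_j$ outside $T_{c_i}$;
\item $N^{(i)}_n=G$ for $n\ge i(b+1)+b$.
\end{enumerate}
Take $N^{(0)}=G$. Given $N^{(i-1)}$, let $M=N^{(i-1)}_a$, where $a$ is the
distance from $c_{i-1}$ to $w_i$. Any $y_j$ in $T_{c_{i-1}}\setminus T_{w_i}$
is an ancestor of $w_i$. So the elements of $M$, viewed on $T_{w_i}$, are
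induced by elements fixing all the $y_j$ outside $T_{w_i}$.

In the copy of $G$ acting on $T_{w_i}$, take commutators of elements of $M$
fixing $c_i$ with elements of the rigid stabilizer of $c_i$. They lie both in
$M$ and in this rigid stabilizer. Hence $N^{(i)}=[M_1,K]$ satisfies (1). If
$n\ge(i-1)(b+1)+b$, then $N^{(i)}_n\supset[G,G]$. By Lemma \ref{lem:comm},
$$
N^{(i)}_{n+b+1}\supset[G,G]_{b+1}\supset K_b=G,
$$
which is (2). If $r\ge1$, the distance from $c_r$ to $v$ is at least
$k(b+1)+b$, and the lemma follows from (1) and (2). If $r=0$, there is nothing
to prove.
\end{proof}

To \emph{cut} a finite rooted tree $S$ at a vertex $v$ means to replace it by
two pieces: the subtree $S_v$ with root $v$, and the tree $S^v$ obtained by
deleting the proper descendants of $v$.

\begin{lem}\label{lem:cut}
Let $S$ have at most $k$ leaves. If every fork which is a proper ancestor of
$v$ has distance at least $\b_k$ from $v$, then
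$$
e(S)=e(S^v)\,e(S_v).
$$
Moreover, $e(S)\ll_k1$ for every $S$ with at most $k$ leaves.
\end{lem}

\begin{proof}
An embedding of $S$ consists of an embedding $\iota$ of $S^v$ and an embedding
of $S_v$ into $T_{\iota(v)}$. Condition on the event that $g$ fixes the image
of $\iota$ pointwise, if this event has positive probability. Then $g$ is
uniform on a coset of the pointwise stabilizer of this image. By Lemma
\ref{lem:indep}, its restriction to $T_{\iota(v)}$ is uniform on $G\varphi$.
Summing over $\iota$ gives the formula.

For the bound, cut at every vertex which has distance exactly $\b_k$ from the
nearest fork above it. Cut also at every fork which has no fork above it at
distance less than $\b_k$. The pieces are paths and fewer than $k$ trees of
height at most $k\b_k$.
\end{proof}

Let $Y_{i,j}$ consist of two paths of lengths $i$ and $j$ which meet only at
the root. By Lemma \ref{lem:cut}, the integer
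$$
\s^2=e(Y_{i,j})\qquad (i,j\ge\b_2)
$$
does not depend on $i,j$, and $\s^2\ll1$. For $n\ge\b_2$ it is the number of
absolutely irreducible $\F_q$-components of the curve $f^n(x)=f^n(y)$ which
are not contained in $f^{n-1}(x)=f^{n-1}(y)$.

Let $Z_0=1,Z_1,Z_2,\dots$ be the Galton--Watson process in which a particle
has $\s^2+1$ children with probability $1/(\s^2+1)$, and no children
otherwise. The offspring distribution has mean $1$ and variance $\s^2$.

\begin{lem}\label{lem:moments}
Let $n\ge1$ and $m_1,\dots,m_k\le n$. The number $s$ of shapes of $k$-tuples
with these levels is at most $(k-1)!\,(n+1)^{k-1}$. Both
$\E(X_{m_1}\cdots X_{m_k})$ and $\E(Z_{m_1}\cdots Z_{m_k})$ are equal to
$$
s\,\s^{2(k-1)}+O_k(n^{k-2}).
$$
\end{lem}

\begin{proof}
Add the marked vertices one at a time. The new shape is determined by the
vertex at which the path to $y_{i+1}$ leaves the tree spanned by the root and
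$y_1,\dots,y_i$. There are at most $i(n+1)$ choices. All but $O_k(1)$ of them
have distance at least $\b_k$ from $y_1,\dots,y_{i+1}$ and from the earlier
forks. So for all but $O_k(n^{k-2})$ shapes this holds at every step.

Such a shape can be cut into paths and $k-1$ copies of $Y_{\b_k,\b_k}$, so
$e(S)=\s^{2(k-1)}$. For the other shapes $e(S)\ll_k1$. The same two facts hold
for the Galton--Watson tree. Indeed, there the expected number of embeddings
of $S$ is the product, over the vertices $v$ of $S$, of the factorial moment
of the offspring distribution whose order is the number of children of $v$.
\end{proof}

\section{Images of iterates}
Put $\kappa=1/(60\log d)$. If $n\le\kappa\log q$ and $k\le5$, the error in
Lemma \ref{lem:weil} is $O(d^{-15n})$. For an interval $I$ of levels, let
$X_I$ be the mean of $X_m$ over $m\in I$. By \eqref{eq:mean}, $\A X_I=1$.

The first lemma says that few points lie below a thin part of a tree.

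\begin{lem}\label{lem:thin}
Suppose that $\s\ne0$. Let $I=\{\ell,\dots,\ell+L-1\}$ and
$\ell+L\le m\le\kappa\log q$. Then for all $H\ge1$
$$
\A\left(X_m\1_{X_I\le H}\right)\ll(H/L)^2.
$$
\end{lem}

\begin{proof}
Write $\b=\b_5$. By \eqref{eq:mean} we may assume that $H\le L/(100\b^2)$. Put
$$
r=\lfloor L/(2\b)\rfloor,\qquad h=\lceil6\b H\rceil,\qquad
J=\{\ell,\ell+\b,\dots,\ell+(r-1)\b\}.
$$
Then $r\ge L/(3\b)$, $h\le r$ and $hr\ge2HL$.

Let $x$ be a vertex of level $m$ in one of our trees. For $j\in J$, let
$W_j(x)$ count the vertices $y$ whose last common ancestor with $x$ has level
$j$, and whose own level lies in $[j+\b,j+\b+h)$. Put
$$
D(x)=\sum_{j\in J}\left(W_j(x)-\s^2h\right).
$$
The vertices counted by the various $W_j(x)$ are distinct and have levels in
$I$. Hence $\sum_jW_j(x)\le LX_I$, and
\begin{equation}\label{eq:Dlarge}
X_I\le H\quad\Longrightarrow\quad|D(x)|\ge hr/2\quad\mbox{for all }x.
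\end{equation}

Consider first the random tree $\cT_g$. The formula
$\widehat\E F=\E\sum_xF(x)$ defines a probability measure on pairs $(g,x)$,
because $\E X_m=1$. Let $\sum_jk_j\le4$. Then $\widehat\E\prod_jW_j^{k_j}$ is
a sum of numbers $e(S)$. Each shape $S$ here is a path of length $m$ with a
tree attached at each level $j$ for which $k_j>0$, and the shapes of the
attached trees range independently. Cut the path at the levels
$\ell,\ell+\b,\dots,\ell+r\b$. Lemma \ref{lem:cut} gives
$$
\widehat\E\prod_{j\in J}W_j^{k_j}=\prod_{j\in J}\mu_{k_j},
$$
where $\mu_k=\widehat\E W_j^k$ does not depend on $j$.

We have $\mu_1=\sum_{\b\le i<\b+h}e(Y_{\b,i})=\s^2h$. For $k\le4$ there are
$h^k$ choices for the levels of $k$ attached vertices, and then $O(h^{k-1})$
choices for their shape. So $\mu_k\ll h^{2k-1}$ for $1\le k\le4$. Thus the
mixed moments of the $W_j$ of order at most $4$ are those of independent
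variables with mean $\s^2h$, and
$$
\E\sum_xD(x)^4\ll rh^7+r^2h^6\ll r^2h^6.
$$

The sum $\sum_xD(x)^4$ is a linear combination of functions $\emb(S,\cdot)$,
where $S$ has at most $5$ leaves and height $m$. The absolute values of the
coefficients add up to $m^{O(1)}$. By Lemma \ref{lem:weil}, replacing $\E$ by
$\A$ changes the result by $O(m^{O(1)}d^{-15m})=O(1)$. Now \eqref{eq:Dlarge}
gives
$$
\A\left(X_m\1_{X_I\le H}\right)\ll\frac{r^2h^6}{(hr)^4}\ll(H/L)^2.
$$
\end{proof}

\begin{lem}\label{lem:survive}
Suppose that $\s\ne0$, $1\le H\le L$ and $2L\le n\le\kappa\log q$. Let
$I=\{n-2L,\dots,n-L-1\}$. Then
$$
\A\,\1_{X_n>0,\ X_I\le H}\ll H/L^2.
$$
\end{lem}

\begin{proof}
We may assume that $L\ge3$. Put $H_i=16^{-i}H$ and $L_i=\lfloor2^{-i}L\rfloor$.
Let $i_0$ be the first index with $H_{i_0}<1$. Then
$2^{i_0}\le2L^{1/4}\le L$, so $L_i\ge2^{-i-1}L$ for $i\le i_0$. Let
$J_0=I,J_1,\dots,J_{i_0}$ be consecutive intervals of lengths
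$L_0,\dots,L_{i_0}$. All their elements are less than $n$.

If $X_n>0$, then $X_{J_{i_0}}\ge1>H_{i_0}$. If also $X_{J_0}\le H_0$, there is
an $i<i_0$ with
$$
X_{J_i}\le H_i,\qquad X_{J_{i+1}}>H_{i+1}.
$$
Apply Lemma \ref{lem:thin} to $J_i$ and average over $m\in J_{i+1}$. The
proportion of points $z$ for which the last two inequalities hold is at most
$$
\frac1{H_{i+1}}\,\A\left(X_{J_{i+1}}\1_{X_{J_i}\le H_i}\right)
\ll\frac{H_i^2}{H_{i+1}L_i^2}\ll4^{-i}\frac H{L^2}.
$$
It remains to sum over $i$.
\end{proof}

\begin{teo}\label{teo:order}
Let $f$ have delay $b$. For $1\le n\le\kappa\log q$ one has
$$
I_n(f)\asymp\frac q{1+\s^2n}.
$$
If $\s\ne0$, then $\Per(f)$ and every forward orbit in $\PP^1(\F_q)$ have
$O(q/\log q)$ elements.
\end{teo}

\begin{proof}
Lemmas \ref{lem:weil} and \ref{lem:moments} give $\A X_n^2=\s^2n+O(1)$. The
lower bound follows from \eqref{eq:mean} and the Cauchy--Schwarz inequality.

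For the upper bound we may assume that $\s\ne0$ and $n\ge2$. Take
$H=L=\lfloor n/2\rfloor$ in Lemma \ref{lem:survive}. Since $\A X_I=1$, the
proportion of $z$ with $X_I>H$ is at most $1/H$. Hence $\A\1_{X_n>0}\ll1/n$.

Finally, $\#\Per(f)\le I_n(f)$, and an orbit has at most $n+I_n(f)$ elements.
Take $n=\lfloor\kappa\log q\rfloor$. If this is $0$, then $q$ is bounded.
\end{proof}

For the asymptotic formula we use the theorems of Kolmogorov and Yaglom
\cite[Chapter I, \S9]{AN}: if $\s\ne0$, then for each $y\ge0$
\begin{equation}\label{eq:KY}
\lim_{n\to\infty}n\,\Prob(Z_n>yn)=\frac2{\s^2}\,e^{-2y/\s^2}.
\end{equation}

\begin{teo}\label{teo:asymp}
Fix $d$, $b$ and $y\ge0$. Let $f$ have degree $d$ and delay $b$, and let
$\s\ne0$. If $n\to\infty$ and $n=o(\log q)$, then, uniformly in $f$,
$$
\#\{z\in\PP^1(\F_q):X_n(z)>yn\}
=\left(\frac2{\s^2}\,e^{-2y/\s^2}+o(1)\right)\frac qn.
$$
In particular, $I_n(f)=(2/\s^2+o(1))\,q/n$.
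\end{teo}

\begin{proof}
It suffices to consider a sequence of triples $(q,f,n)$ with constant $\s$.
For each term choose an interval $I\subset\{0,\dots,n\}$, and define $Z_I$ in
the same way as $X_I$. Define probability measures on $[0,\infty)$ by
$$
\int\psi\,d\lambda=\A\bigl(X_I\,\psi(X_I/n)\bigr),\qquad
\int\psi\,d\lambda'=\E\bigl(Z_I\,\psi(Z_I/n)\bigr).
$$
For fixed $k$ the error in Lemma \ref{lem:weil} is $q^{-1/2+o(1)}$. So by
Lemma \ref{lem:moments} the $k$-th moments of $\lambda$ and $\lambda'$ differ
by $o(1)$, and both are at most $k!\,\s^{2k}+o(1)$. Thus the two sequences are
tight, and their limit points are determined by their moments. It follows that
$\int\psi\,d\lambda-\int\psi\,d\lambda'\to0$ for every bounded continuous
$\psi$. Taking $\psi(u)=\chi(u)/u$, we get
\begin{equation}\label{eq:compare}
n\,\A\,\chi(X_I/n)=n\,\E\,\chi(Z_I/n)+o(1)
\end{equation}
for every bounded continuous $\chi$ which vanishes near $0$.

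With $I=\{n\}$, formulas \eqref{eq:KY} and \eqref{eq:compare} prove the
theorem for $y>0$. Letting $y\to0$ gives the lower bound for $y=0$.

For the upper bound fix $0<2\e<\eta<1/4$. Use Lemma \ref{lem:survive} with
$L=\lfloor\eta n\rfloor$ and $H=\e n$, and use \eqref{eq:compare} for the same
interval $I$. Since $Z_I>0$ implies $Z_{n-2L}>0$, we obtain
\begin{align*}
n\,\A\1_{X_n>0}&\le n\,\A\1_{X_I>\e n}+O(\e/\eta^2)\\
&\le n\,\Prob(Z_{n-2L}>0)+o(1)+O(\e/\eta^2)\\
&=\frac2{\s^2(1-2\eta)}+o(1)+O(\e/\eta^2).
\end{align*}
Let first $\e$ and then $\eta$ tend to $0$.
\end{proof}

\section{Inertia groups}
It remains to bound the delay in terms of the degree. Let $U$ be the affine
line over $\Fb$ if $f$ is a polynomial of degree prime to $q$, and let
$U=\PP^1(\Fb)$ otherwise. All points in this section lie in $U$. Let $V$ be
the set of critical values of $f$ in $U$, and let $P=\bigcup_{i\ge0}f^i(V)$.
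The set $P$ is finite, and $\#V\le2d-2$.

We recall some standard facts. An extension to $\Omega$ of the place $t=y$
defines an \emph{inertia group at} $y$ in $G$, and all such groups are
conjugate. It also assigns to each vertex of level $n$ a \emph{value} in
$f^{-n}(y)$. The vertices with value $z$ form one orbit of the inertia group,
whose size is the ramification index of $f^n$ at $z$. The stabilizer of such a
vertex induces on its subtree an inertia group at $z$. An inertia group at $z$
is trivial exactly when $z\notin P$. Consequently, for a closed normal
subgroup $N$,
\begin{equation}\label{eq:down}
\begin{array}{c}
\mbox{if $N$ contains the inertia groups at $f^n(z)$,}\\
\mbox{then $N_n$ contains the inertia groups at $z$.}
\end{array}
\end{equation}
The inertia groups at the points of $U$ generate $G$ topologically. Indeed, a
connected cover of $\PP^1$ is trivial if it is unramified over the affine line
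and at most tamely ramified at infinity.

\begin{dfn}
A point of $P$ is \emph{singular} if it is a critical value or has at least
two preimages in $P$.
\end{dfn}

Since $f(P)\subset P$, we have
\begin{equation}\label{eq:count}
\sum_{y\in P}\bigl(\#(f^{-1}(y)\cap P)-1\bigr)=0.
\end{equation}
Only the points of $V$ can give negative terms. So at most $\#V$ terms are
positive, and there are at most $4d-4$ singular points.

\begin{lem}\label{lem:good}
If $z\in P$ and $f(z)$ is not singular, then $K$ contains the inertia groups
at $z$.
\end{lem}

\begin{proof}
An inertia group at $f(z)$ fixes level $1$. It acts trivially on all subtrees
with roots on this level, except the one whose root has value $z$.
\end{proof}

\begin{assum}\label{ass:noB}
There is no finite nonempty set $B\subset U$ such that $f(B)\subset B$ and
every point of $f^{-1}(B)\setminus B$ is critical.
\end{assum}

\begin{lem}\label{lem:full}
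Suppose that Assumption {\rm\ref{ass:noB}} holds. If a closed normal subgroup
$N$ of $G$ is transitive on level $8d$, then $N_{8d}=G$.
\end{lem}

\begin{proof}
Call $y$ \emph{free} if $y=f^j(u)$ for some $j\ge0$ and $u\notin P$, with
$f^j$ unramified at $u$. Points outside $P$ are free with $j=0$, and
nonsingular points of $P$ are free with $j=1$. So if $j$ is minimal for $y$,
the points $f^2(u),\dots,f^j(u)$ are distinct and singular, and $j\le4d-3$.
The preimages of a point outside $P$ are not critical and lie outside $P$.
Therefore any $j\ge4d$ can be used for any free point.

There are at most $4d-4$ points which are not free, and they contain no cycle.
Indeed, given such a cycle, let $B$ consist of all $y$ such that, for some
$j\ge0$, the point $f^j(y)$ is in the cycle and $f^j$ is unramified at $y$. No
point of $B$ is free, so $B$ is finite. This set contradicts Assumption
\ref{ass:noB}.

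Now let $z\in U$. By the last paragraph, $y=f^j(z)$ is free for some $j$ with
$4d\le j\le8d$. So an inertia group at $y$ fixes some vertex of level $j$ and
is trivial on its subtree. Its stabilizer of a vertex of level $j$ with value
$z$ induces an inertia group at $z$. The group $N_{8d-j}$ is transitive on
level $j$. By Lemma \ref{lem:comm}, the group $N_{8d}=(N_{8d-j})_j$ contains
the inertia groups at $z$. Since $z$ is arbitrary, $N_{8d}=G$.
\end{proof}

\section{Binary trees and quadratic polynomials}
Let $q$ be odd. Every quadratic polynomial over $\F_q$ is conjugate over
$\F_q$ to one of the form $f=x^2+a$. In this section $a\ne0,-2$, and so
$V=\{a\}$.

\begin{lem}\label{lem:quadB}
Assumption {\rm\ref{ass:noB}} holds for $f$.
\end{lem}

\begin{proof}
For a set $B$ as in the assumption,
$2\#B-1\le\#f^{-1}(B)\le\#B+1$, so $\#B\le2$. If $B=\{y\}$, then $y$ is fixed
and $-y\in\{y,0\}$, which gives $y=a=0$. If $\#B=2$, then $a\in B$,
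$0\notin B$ and $f^{-1}(B)=B\cup\{0\}$. This set is symmetric, so
$B=\{a,-a\}$. Now $a^2+a=\pm a$ gives $a=0$ or $a=-2$.
\end{proof}

\begin{lem}\label{lem:quadK}
The group $K_1$ is transitive on all levels, and $\s^2=1$.
\end{lem}

\begin{proof}
Suppose that both $f(a)$ and $f^2(a)$ are singular. Since $f(a)\ne a$, the
point $f(a)$ has two preimages in $P$. By \eqref{eq:count} it is the only such
point, and $a$ has no preimage in $P$. Hence $f^2(a)\ne a$, and so
$f^2(a)=f(a)$. This gives $f(a)=\pm a$, which is excluded. By Lemma
\ref{lem:good}, $K$ therefore contains the inertia groups at $a$ or at $f(a)$.
Both points are critical values of $f^2$, so $K$ is nontrivial on level $2$.

The inertia group at infinity acts on level $n$ as a cyclic group generated by
a $2^n$-cycle. So $G$ has only one system of blocks of each possible size on
this level, namely the sets of descendants of the vertices of some level $j$.
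The orbits of the normal subgroup $K$ form such a system. For $n\ge2$ we must
have $j\le1$, because $K$ is nontrivial on level $2$. This proves the first
statement. By Lemmas \ref{lem:full} and \ref{lem:quadB}, $f$ has delay $17$,
so $\s^2$ is defined.

Let $v$ and $-v$ be the vertices of level $1$. The elements $v-a$ and $-v-a$
are independent modulo squares in $\Fb(v)$, since $a\ne0$. So the stabilizer
of $v$ is transitive on pairs consisting of a child of $v$ and a child of
$-v$. It contains $K\times K$, and $K_1$ is transitive on all levels. Hence
$G$ is transitive on the embeddings of $Y_{n,n}$ for every $n$, and $\s^2=1$.
\end{proof}

Theorems \ref{teo:order} and \ref{teo:asymp}, with $d=2$ and $b=17$, now give
our main result.

\begin{teo}\label{teo:quadratic}
Let $q$ be odd and $f=x^2+a$, where $a\in\F_q\setminus\{0,-2\}$. The following
statements hold with absolute constants, uniformly in $a$.
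\begin{enumerate}
\item $I_n(f)\asymp q/n$ for $1\le n\le\frac1{60}\log_2q$.
\item $I_n(f)=(2+o(1))\,q/n$ if $n\to\infty$ and $n=o(\log q)$.
\item The map $f$ has $O(q/\log q)$ periodic points in $\F_q$, and every orbit
in $\F_q$ has $O(q/\log q)$ elements.
\end{enumerate}
\end{teo}

\section{Some generalizations: long critical orbits}
Let $f$ again have any degree $d\ge2$. Call a point \emph{long} if its forward
orbit under $f$ has at least $70d^3$ elements.

\begin{assum}\label{ass:long}
Whenever $f=u\circ w$ over $\Fb$ with $\deg u\ge2$, some critical value of $u$
is long.
\end{assum}

If $f$ is indecomposable over $\Fb$, this asks for just one long critical
value.

\begin{lem}\label{lem:longdelay}
If Assumptions {\rm\ref{ass:noB}} and {\rm\ref{ass:long}} hold, then $f$ has
delay $80d^3$. Both assumptions hold if all points of $V$ are long.
\end{lem}

\begin{proof}
Let $V'$ be the set of long points of $V$. Call an index $i$, where
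$0\le i\le70d^3-2$, \emph{bad} if $f^{i+1}(v)$ is singular for some $v\in V'$.
For each $v$ these points are distinct, so there are at most $8d^2$ bad
indices. Since $8d(8d^2+1)\le70d^3-1$, there are $8d$ consecutive indices
$i_1,\dots,i_1+8d-1$ in this range which are not bad.

Let $i$ be one of them. By Lemma \ref{lem:good} and \eqref{eq:down}, $K_i$
contains the inertia groups at all points of $V'$. The orbits of $K_i$ on
level $1$ are blocks of $G$. By L\"uroth's theorem they define a decomposition
$f=u\circ w$, where $\deg u$ is the number of orbits and $u$ is unramified
over $V'$. By Assumption \ref{ass:long}, $\deg u=1$. Thus each of these groups
$K_i$ is transitive on level $1$, and so $K_{i_1}$ is transitive on level
$8d$. Lemma \ref{lem:full} gives $K_{i_1+8d}=G$, and $i_1+8d\le80d^3$.

Now suppose that all points of $V$ are long. A left factor $u$ of degree at
least $2$ has a critical value in $U$, and this value belongs to $V$. So
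Assumption \ref{ass:long} holds. Let $B$ be a set as in Assumption
\ref{ass:noB}. The ramification indices of the critical points add up to at
most $4d-4$. Hence $d\,\#B\le\#B+4d-4$, that is, $\#B\le4$. Also $B$ contains
a critical value, since otherwise $f^{-1}(B)$ would be a subset of $B$ with
$d\,\#B$ elements. This critical value is not long, a contradiction.
\end{proof}

Together with Theorems \ref{teo:order} and \ref{teo:asymp} this proves the
following.

\begin{teo}\label{teo:general}
Let $f\in\F_q(x)$ be separable of degree $d\ge2$ and satisfy Assumptions
{\rm\ref{ass:noB}} and {\rm\ref{ass:long}}. Then, with constants depending
only on $d$,
$$
I_n(f)\asymp\frac q{1+\s^2n}\qquad\mbox{for }1\le n\le\tfrac1{60}\log_dq.
$$
If $\s\ne0$, then $\#\Per(f)\ll q/\log q$, and $I_n(f)=(2/\s^2+o(1))\,q/n$ as
$n\to\infty$ with $n=o(\log q)$.
\end{teo}

We finish with the maps over number fields considered in \cite{JKMT,Juul}.

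\begin{cor}\label{cor:numberfield}
Let $f$ be a rational function of degree $d\ge2$ over a number field. Suppose
that the points $f^m(\gamma)$ are pairwise distinct, where $m\ge0$ and
$\gamma$ runs over the critical points, omitting $\infty$ if $f$ is a
polynomial. Let $\mathfrak p$ be a prime of good reduction with residue field
$\F_q$. Then either $f_{\mathfrak p}$ permutes $\PP^1(\F_q)$, or
$$
\#\Per(f_{\mathfrak p})\ll_f\frac q{\log q}.
$$
\end{cor}

\begin{proof}
Put $b=80d^3$ and $n=3(b+1)$. Discard finitely many primes. Then the reduction
is separable, and its critical orbits in $U$ have no collisions during the
first $n$ steps. By Lemma \ref{lem:longdelay} it has delay $b$.

By \cite[Theorem 3.1]{JKMT}, if the inertia groups at the images of some
critical points generate the group on level $1$, and the orbits of these
points have no collisions with any critical orbit for $n$ steps, then $G$ acts
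on level $n$ as the full iterated wreath product of that group. This applies
here. So the orbit of an embedding of $Y_{n,n}$ is determined by the orbit of
its pair of vertices on level $1$. Hence $\s^2$ is the number of absolutely
irreducible $\F_q$-components of $f_{\mathfrak p}(x)=f_{\mathfrak p}(y)$ other
than the diagonal. If there are none, then $f_{\mathfrak p}$ is an exceptional
cover, and such a cover is bijective on rational points \cite{GTZ}. Otherwise
Theorem \ref{teo:order} applies.
\end{proof}

\begin{rk}
The restriction $n\ll\log q$ enters only through Lemma \ref{lem:weil}. It is
the range in which the Weil bound says anything about the curve
$f^n(x)=f^n(y)$. Theorem \ref{teo:order} is sharp throughout the range stated
there, so a better bound for $\#\Per(f)$ along these lines would require
information on larger iterates.
\end{rk}

\end{document}
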